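# Short Approximate Distance Labels within Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** *How long must vertex labels be, if any two of them are to give a distance in a planar graph up to a factor $1+\varepsilon$?* The classical schemes of Thorup and Klein store $O(\varepsilon^{-1}\log n)$ distances per vertex, while the known lower-bound construction only forces $\Omega(\varepsilon^{-1/2})$ bits. We show that the lower bound has the right exponent.

- Every undirected $n$-vertex planar graph with positive edge lengths has a hub labeling of stretch $1+\varepsilon$ with $O(\varepsilon^{-1/2}\log^8(2/\varepsilon)\log^2 n)$ hubs per vertex.
- For integer lengths at most $n$, the optimal label length is therefore $\min\{\varepsilon^{-1/2},\sqrt n\}$, up to polylogarithmic factors, for every $\varepsilon$.

The proof cuts the distances from each vertex to a separator into few intervals, on each of which they are almost determined by two numbers. We also obtain sparser Steiner spanners for planar metrics, and we extend the hub labelings to every fixed surface.

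## 1 Introduction

Graphs are undirected and connected, with positive real edge lengths. Logarithms are in base two, and $0<\varepsilon\le1$.

A *distance labeling scheme of stretch $1+\varepsilon$* assigns a bit string to each vertex. From the strings of $u$ and $v$ alone, one must compute a number between $\mathrm{dist}(u,v)$ and $(1+\varepsilon)\,\mathrm{dist}(u,v)$. A particularly simple kind is a *hub labeling* [9]. It assigns a set of vertices $\mathrm{Hub}(u)$ to each $u$, so that every pair $u,v$ has some $w\in \mathrm{Hub}(u)\cap \mathrm{Hub}(v)$ with
$$\mathrm{dist}(u,w)+\mathrm{dist}(w,v)\le(1+\varepsilon)\,\mathrm{dist}(u,v).$$
The label of $u$ then lists its hubs and its distances to them.

For planar graphs, Thorup [25] and Klein [15] showed that $O(\varepsilon^{-1}\log n)$ distances per vertex suffice. They separate the graph recursively by shortest paths, and connect each vertex to $O(1/\varepsilon)$ portals on each path. In the other direction, the grids of Gavoille, Peleg, Pérennes and Raz [13], in the form given by Abboud and Dahlgaard [1], yield the following bound.

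**Observation 1.** *For planar graphs with at most $n$ vertices and integer lengths at most $n$, stretch $1+\varepsilon$ requires labels of $\Omega(\min\{\varepsilon^{-1/2},\sqrt n\})$ bits.*

*Proof.* Take the largest $q$ with $(q+1)^2\le n$ and $4q^2\varepsilon<1$. We may assume that $q$ is large. Let $M$ be a $q\times q$ binary matrix, and consider the grid with rows $0,\dots,q$ and columns $1,\dots,q+1$. Horizontal edges have length $2q$, and vertical edges in column $c$ have length $2c$. For $1\le r,c\le q$, a diagonal of length $2q+2c-M_{rc}$ joins $(r-1,c)$ to $(r,c+1)$.

Fix $1\le i,j\le q$ and put $D=2q(q+1-j)+2ij$. We claim that the distance from $(0,j)$ to $(i,q+1)$ is $D-M_{ij}$. This length is attained by going down to $(i-1,j)$, taking the diagonal, and going right.

Conversely, charge $2q$ to every change of column, and the rest of each length to a change of row. Suppose that a path moves left at some time, and that its leftmost column is $j-t$. Compared with $D$, it pays at least $4q\max\{t,1\}$ more for columns and saves at most $(2t+1)i$ on rows, so it is too long. On any other path, a change of row costs $2j$ inside column $j$, costs $2j-M_{rj}$ on a diagonal leaving that column, and costs at least $2j+1$ afterwards. So the length is at least $D-1$, and it is less than $D$ only if the path takes the diagonal into $(i,j+1)$ and $M_{ij}=1$.

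These distances are integers at most $4q^2$, so stretch $1+\varepsilon$ determines them exactly. Hence $2q$ labels determine the $q^2$ bits of $M$. ∎

The exponent of $1/\varepsilon$ thus lies between $1/2$ and $1$. To our knowledge, neither bound on it has been improved. We prove that it equals $1/2$.

**Related work.** The portal method extends to surfaces [14] and to minor-free graphs [3], again with linear dependence on $1/\varepsilon$. Centralized distance oracles can have a much smaller dependence [18], but their queries read shared data, so they do not give labels. Exact labels for polynomially bounded lengths have size $\sqrt n$, up to a logarithmic factor [13].

In the Euclidean plane, Steiner $(1+\varepsilon)$-spanners on $t$ points need about $t/\sqrt\varepsilon$ edges, and about that many suffice [19, 5]. For general planar metrics, the bound of Bhore et al. [4] is nearly linear in $t/\varepsilon$.

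The closest techniques concern distances to a face. For unit lengths, Abboud, Gawrychowski, Mozes and Weimann [2] compress such distances with unit-Monge matrices, and Rotbart and Weimann [23] give near-optimal exact labels to the vertices of one face. We use a non-alternation property due to Li and Parter [20], which Zheng and Prigan [26] recently formulated for arbitrary lengths in terms of pseudolines.

**Our results.** Our use of intervals resembles the work of Ducoffe, Habib and Viennot [10] on the diameter of split graphs. They order a separator, the clique, so that each neighbourhood consists of few intervals, and they compare neighbourhoods interval by interval using range trees. They also relate the number of intervals to the VC-dimension and to the stabbing number of Chazelle and Welzl [6].

Our separator is a shortest path with $k$ portals, and we describe a vertex by its *profile* of distances to the portals.

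- In Sec. 2 we cut every profile into about $\sqrt k$ intervals. On each interval, the profile is determined, up to a constant error, by an offset and an integer *slope*.
- In Sec. 3 we show that each vertex needs to know only about $\sqrt k$ of the interval–slope pairs used by all the other vertices. We then replace each pair by a few hubs, which may lie far from the path. This gives our main result, Theorem 1.

Leaving the path is necessary. If a vertex is joined to all the portals by edges as long as the path, it needs $\Omega(1/\varepsilon)$ hubs on the path.

Labels, spanners and surfaces are treated in Sec. 4. Our gain is in the dependence on $\varepsilon$: for constant $\varepsilon$, the labels of [25, 15] remain shorter by a factor $\log n$.

## 2 Distance profiles and intervals

Let $k=2^\ell\ge4$ and $Z=\{0,\dots,k-1\}$. We also regard $Z$ as a cycle in which $0$ follows $k-1$. For a real function $\varphi$ on $Z$ and $I\subseteq Z$, write $\mathrm{osc}_I(\varphi)=\max_I\varphi-\min_I\varphi$.

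**Profiles.** We say that $\varphi$ *alternates* if there are four points $z_1,z_2,z_3,z_4$, in this cyclic order, with
$$\min\{\varphi(z_1),\varphi(z_3)\}>\max\{\varphi(z_2),\varphi(z_4)\}.$$
A *profile family* is a finite indexed family of real functions on $Z$ with two properties. Every member $g$ satisfies $|g(z+1)-g(z)|\le1$ for $0\le z<k-1$, and no difference of two members alternates.

We use the following consequence of the Jordan curve theorem.

> (J) Let four vertices appear in this order on a cycle that bounds a face of a plane graph. Every connected subgraph containing the first and the third meets every connected subgraph containing the second and the fourth.

**Lemma 1** (cf. [20, 26]). *Let $p_0,\dots,p_{k-1}$ appear in this order on a cycle bounding a face of a plane graph, with $\mathrm{dist}(p_i,p_{i+1})\le1$. The functions $g_v(i)=\mathrm{dist}(v,p_i)$, for all vertices $v$, form a profile family.*

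*Proof.* The first property is the triangle inequality. Let $\varphi(w)=\mathrm{dist}(u,w)-\mathrm{dist}(v,w)$. If $w$ is on a shortest path from $v$ to $p_i$, then $\varphi(w)\ge\varphi(p_i)$. If $w$ is on a shortest path from $u$ to $p_i$, then $\varphi(w)\le\varphi(p_i)$. In an alternation, the shortest paths from $v$ to the two high points would thus be disjoint from those from $u$ to the two low points. This contradicts (J). ∎

**Lemma 2.** *Suppose that $\varphi$ does not alternate. Every set $\{z:\varphi(z)<c\}$ is an interval of the cycle $Z$. Moreover, among any pairwise disjoint intervals of $\{0,\dots,k-1\}$, there are at most two on which $\varphi$ is not monotone.*

*Proof.* The first claim is immediate. If $\varphi$ is not monotone on an interval, that interval contains three points whose middle value is strictly larger than the other two (a peak), or strictly smaller (a valley). Suppose that two disjoint intervals have peaks. Then the three points of a lower peak, together with the top of the other, form an alternation. The same holds for valleys. ∎

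**VC-dimension.** The next lemma, which follows [20], removes all dependence on the size of the graph.

**Lemma 3.** *Every profile family has a subfamily of $O(k^6)$ members that contains, for each member $g$, some $\bar g$ with $\mathrm{osc}_Z(g-\bar g)<2$.*

*Proof.* Shift all members so that $g(0)=0$. Associate with $g$ the set of pairs $(z,c)\in Z\times\{-k,\dots,k\}$ with $c\le g(z)$. Four shattered pairs would have distinct first coordinates. Ordered by these coordinates, they would give a member containing exactly the first and third pairs, and another containing exactly the second and fourth. Their difference would alternate.

So the VC-dimension is at most three, and the Sauer–Shelah lemma [24] leaves $O(k^6)$ distinct sets. Two members with the same set differ by less than $1$ everywhere. Keep one member for each set. ∎

**Few intervals per profile.** The *dyadic intervals* are $Z$, its two halves, their halves, and so on. They form a binary tree of depth $\ell$.

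Let $I=[\alpha,\beta]$ be a dyadic interval at depth $j\ge1$. Its *side intervals* are the siblings of $I$ and of its ancestors. They partition $Z\setminus I$. Number them $S_1,\dots,S_j$ in cyclic order, starting just after $\beta$, and put
$$y_s=\min S_s,\qquad A_s=S_1\cup\dots\cup S_{s-1},\qquad B_s=S_{s+1}\cup\dots\cup S_j.$$
For a profile $g$, let $g^I=g-g(\alpha)$, as a function on all of $Z$. The *slope* of $g$ on $I$ is $\lfloor g^I(\beta)\rfloor$. It takes fewer than $2|I|$ values.

Let $\Lambda$ be a subfamily, whose members we call *landmarks*. The interval $I$ is *supported* for $g$ if:

- **(a)** $g-x$ is monotone on $I$ for every $x\in\Lambda$;
- **(b)** for every $s\le j$, some $x\in\Lambda$ has the same slope as $g$ on $I$ and satisfies $x^I(y_s)\ge g^I(y_s)$.

**Proposition 1.** *Every profile family with $O(k^6)$ members has a set of $O(\ell\sqrt k)$ landmarks for which each member has $O(\ell^2\sqrt k)$ unsupported intervals.*

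*Proof.* We first secure (b), by a sampling argument in the style of [7]. Let $m=\lceil\sqrt k\rceil$, and draw $g_0,\dots,g_m$ independently and uniformly from the family.

Fix $I$ and $s$. For each slope, at most one index $i$ with that slope has a value $g_i^I(y_s)$ strictly larger than those of all other indices with that slope. By symmetry, $g_0$ violates (b) for this $I$ and $s$, with landmarks $g_1,\dots,g_m$, with probability at most $2|I|/(m+1)$. Summing over $I$ and $s$, the expected number of violations is at most $2\ell^2\sqrt k$.

By Markov's inequality, with probability at least $1/2$ the landmarks $g_1,\dots,g_m$ leave at least half of the members with at most $8\ell^2\sqrt k$ violations. Repeat the construction on the remaining members. After $O(\ell)$ rounds none remains. Let $\Lambda$ be the union of the chosen landmarks. Adding landmarks never destroys (b).

Finally, by Lemma 2, each landmark makes $g$ violate (a) on at most two intervals of each depth. This adds at most $2\ell|\Lambda|$ unsupported intervals. ∎

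Fix such landmarks. For a member $g$, split $Z$ into halves, and keep splitting every unsupported interval that has more than one point. We obtain a tree $T(g)$ with $O(\ell^2\sqrt k)$ nodes. Its leaves partition $Z$, and we call them the *pieces* of $g$. Every piece is supported or is a single point.

By (a), a landmark $x$ with the same slope as $g$ on a supported interval $I$ satisfies
$$\mathrm{osc}_I(x-g)<1,\qquad\text{and hence}\qquad |x^I-g^I|<1\text{ on }I.\tag{1}$$
By (b), there is such a landmark. So any two members that have the piece $I$, with the same slope, satisfy
$$\mathrm{osc}_I(g-g')<2.\tag{2}$$
This is also true, trivially, when $I$ is a single point.

Condition (b) only concerns a few points, but non-alternation extends it to almost all of $Z\setminus I$.

**Lemma 4.** *Let $I$ be supported for $g$. There are an index $s$ and landmarks $x,x'$, with the same slope as $g$ on $I$, such that $x^I\ge g^I$ on $A_s$ and $x'^I\ge g^I$ on $B_s$.*

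*Proof.* For each $s$, let $x_s$ be given by (b), and let $N_s=\{z:x_s^I(z)<g^I(z)\}$. By Lemma 2, this is an interval of the cycle. It contains neither $\alpha$ nor $y_s$.

Let $s$ be the largest index for which $N_s$ avoids $A_s$. It exists because $A_1$ is empty. Put $x=x_s$. If $s=j$, then $B_s$ is empty and we take $x'=x$. Otherwise $N_{s+1}$ meets $A_{s+1}$, so it lies in the open arc from $\alpha$ to $y_{s+1}$. It therefore avoids $B_s$, and we take $x'=x_{s+1}$. ∎

## 3 Hub labelings with few hubs

**Theorem 1.** *Every $n$-vertex planar graph has a hub labeling of stretch $1+\varepsilon$ with*
$$O\big(\varepsilon^{-1/2}\log^8(2/\varepsilon)\,\log^2 n\big)$$
*hubs per vertex. It can be computed in expected time polynomial in $n$ and $1/\varepsilon$.*

The length of a shortest route through a separator is the minimum of the sum of two profiles. We study such minima in Sec. 3.1, turn them into hubs in Sec. 3.2, and prove the theorem in Sec. 3.3.

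### 3.1 Matching two profiles

Let $h$ be a real function on $Z$. A dyadic interval $I\ne Z$ is *near-minimal* for $h$ if all points $y\notin I$ with $h(y)\le\min_Ih$ lie in a single side interval of $I$.

**Lemma 5.** *Every function has $O(\ell^2)$ near-minimal intervals.*

*Proof.* Call a dyadic interval $J\neq Z$ *losing* if its sibling contains a point $y$ with $h(y)\le\min_Jh$. Of two siblings, at least one is losing. If $J\supseteq I$ is losing, then its sibling is a side interval of $I$ that contains a point with $h(y)\le\min_Ih$.

So the path from the root to a near-minimal interval enters at most one losing interval. Such a path is determined by its length and, if it has a losing step, by the depth and direction of that step. ∎

The next lemma is the heart of the proof. Note that $f$ is arbitrary in it.

**Lemma 6.** *Consider a profile family with landmarks $\Lambda$ as in Proposition 1, a real function $f$ on $Z$, and a dyadic interval $I\ne Z$. Let $\Sigma(f,I)$ be the set of slopes on $I$ of those members $g$ that have $I$ as a piece and satisfy*
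$$\min_{Z\setminus I}(f+g)>\min_I(f+g)+3.\tag{3}$$
*Then*
$$|\Sigma(f,I)|\le\ell+|\{x\in\Lambda: I\text{ is near-minimal for }f+x\}|.$$

*Proof.* If $I$ is a single point, there is only one slope. Otherwise, write $\mu(g)=\min_I(f+g^I)$. For each slope in $\Sigma(f,I)$, choose a member $g$ as in the statement, and take $s,x,x'$ from Lemma 4. By (1), both $\mu(x)$ and $\mu(x')$ are within $1$ of $\mu(g)$. By (3),
$$f+x^I>\mu(g)+3\ \text{ on }A_s,\qquad f+x'^I>\mu(g)+3\ \text{ on }B_s.\tag{4}$$

If $I$ is near-minimal for $f+x$ or for $f+x'$, charge the slope to that landmark. A landmark has only one slope on $I$, so it is charged at most once.

Otherwise, by (4), there must be points $b\in B_s$ and $a\in A_s$ with
$$f(b)+x^I(b)\le\mu(g)+1,\qquad f(a)+x'^I(a)\le\mu(g)+1.\tag{5}$$
In this case charge the slope to the index $s$. It remains to show that no index is charged twice.

Suppose that two slopes are charged to $s$. Use the subscript $1$ for the objects associated with the smaller slope, and $2$ for the larger. Put
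$$\varphi=\big(x_1^I-\mu(g_1)\big)-\big(x_2'^I-\mu(g_2)\big).$$
Subtracting (5) from (4), at $a_2$ and at $b_1$, gives
$$\varphi(a_2)>2,\qquad\varphi(b_1)<-2.$$
Since $x_1$ has a smaller slope than $x_2'$, we also have $\varphi(\alpha)>\varphi(\beta)$.

Let $\psi=g_1^I-x_2'^I$. It is monotone on $I$ by (a), with $\psi(\alpha)=0$ and $\psi(\beta)<0$. Hence $\psi(\beta)\le\mu(g_1)-\mu(x_2')\le0$. Since $|\mu(x_2')-\mu(g_2)|\le1$, it follows that
$$-1\le\mu(g_2)-\mu(g_1)\le1-\psi(\beta).$$
The middle term equals $\varphi(\alpha)$, so $\varphi(\alpha)\ge-1$. Moreover,
$$\varphi(\beta)\le1-\psi(\beta)+x_1^I(\beta)-x_2'^I(\beta)=1+x_1^I(\beta)-g_1^I(\beta)<2.$$
Altogether,
$$\min\{\varphi(\alpha),\varphi(a_2)\}>\max\{\varphi(\beta),\varphi(b_1)\}.$$
The points $\alpha,\beta,a_2,b_1$ are in this cyclic order, so $x_1-x_2'$ alternates. This is a contradiction. ∎

To create the margin required in (3), we use a version of the isolation lemma of Mulmuley, Vazirani and Vazirani [22]. Say that $z^*$ is an *isolated minimum* of $h$ if $h(z)>h(z^*)+3$ for all $z\ne z^*$.

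**Lemma 7.** *Given $k^{O(1)}$ real functions on $Z$, there is a set $\Theta$ of $O(\ell)$ functions $Z\to[0,14\ell^2]$ such that, for each given $h$, some $h+\theta$ with $\theta\in\Theta$ has an isolated minimum.*

*Proof.* Draw $c_1,\dots,c_\ell$ independently and uniformly from $\{1,\dots,14\ell\}$. Let $\theta(z)$ be the sum of the $c_j$ for which the $j$-th bit of $z$ is $1$.

Let $D_j$ be the minimum of $h+\theta$ over the points whose $j$-th bit is $1$, minus its minimum over the other points. Then $D_j-c_j$ does not depend on $c_j$, so $|D_j|\le3$ has probability at most $7/(14\ell)$. With probability at least $1/2$, we have $|D_j|>3$ for all $j$. The minimum is then isolated, since every other point differs from the minimizer in some bit. By a union bound, $O(\ell)$ independent choices serve all the given functions. ∎

A *bundle* is a pair $(I,X)$, where $I$ is a dyadic interval and $X$ is a nonempty subset of one profile family, such that $\mathrm{osc}_I(g-g')\le6$ for all $g,g'\in X$.

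**Proposition 2.** *Given two profile families, there are a collection of bundles and, for each profile, a list of bundles from the collection, with the following properties.*

1. *Each profile belongs to $O(\ell^2\sqrt k)$ bundles, and its list has $O(\ell^4\sqrt k)$ bundles.*
2. *For any profiles $f,g$, from the same family or not, some bundle $(I,X)$ contains one of them, is in the list of the other, and satisfies*
$$\min_I(f+g)\le\min_Z(f+g)+14\ell^2+4.$$

*Proof.* First suppose that both families have $O(k^6)$ members. Choose landmarks and pieces for each family. For each family, interval $I$ and slope $\sigma$, form the bundle of the members that have the piece $I$ with slope $\sigma$, if there are any. By (2), the oscillations in it are less than $2$. Each profile belongs to one bundle per piece.

Apply Lemma 7 to all sums of two profiles. For each of the two families, each $\theta\in\Theta$, and each node $I\ne Z$ of $T(f)$, put in the list of $f$ the bundles on $I$ whose slopes are in $\Sigma(f+\theta,I)$. For one family and one $\theta$, Lemmas 5 and 6 bound their number by
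$$\ell\,|T(f)|+O(\ell^2)\,|\Lambda|=O(\ell^3\sqrt k).$$
This proves the first property.

For the second, take $\theta\in\Theta$ such that $f+g+\theta$ has an isolated minimum $z^*$. Then $(f+g)(z^*)\le\min_Z(f+g)+14\ell^2$. The pieces of $f$ and $g$ that contain $z^*$ are dyadic, so they are nested. By symmetry, assume that the piece $I$ of $g$ contains the piece of $f$. Then $I$ is a node of $T(f)$, and (3) holds with $f+\theta$ in place of $f$. So the bundle of $g$ on $I$ is in the list of $f$.

For arbitrary families, apply this construction to the subfamilies of Lemma 3. Let each $g$ inherit the bundles and the list of $\bar g$. The oscillations in a bundle grow by at most $4$, and so does the error in the second property. ∎

### 3.2 The case of one shortest path

We now show that the shortest paths between the portals of a bundle and its members can be routed through few vertices.

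**Lemma 8.** *In the setting of Lemma 1, let $(I,X)$ be a bundle. There are vertex sets $U(i)$ for $i\in I$, and $U'(v)$ for $g_v\in X$, each of size $O(\ell^2)$, such that every pair $i,v$ has some $w\in U(i)\cap U'(v)$ with*
$$\mathrm{dist}(p_i,w)+\mathrm{dist}(w,v)\le\mathrm{dist}(p_i,v)+18.$$

*Proof.* Fix a member $g_r\in X$ and a shortest-path tree rooted at $r$. For $j\in I$, let $Q_j$ be the tree path from $p_j$ to $r$.

*Hubs on one path.* Fix $j$. For $w\in Q_j$, define
$$e_i(w)=\mathrm{dist}(p_i,w)+\mathrm{dist}(w,r)-\mathrm{dist}(p_i,r),$$
$$e'_v(w)=\mathrm{dist}(p_j,w)+\mathrm{dist}(w,v)-\mathrm{dist}(p_j,v).$$
Both are nonnegative. By the triangle inequality, as $w$ moves from $p_j$ to $r$, the function $e_i$ is nonincreasing and ends at $0$, while $e'_v$ is nondecreasing and starts at $0$. Furthermore,
$$e_i(w)+e'_v(w)=\big[\mathrm{dist}(p_i,w)+\mathrm{dist}(w,v)-\mathrm{dist}(p_i,v)\big]+\kappa,\tag{6}$$
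where $\kappa=(g_v-g_r)(i)-(g_v-g_r)(j)$ satisfies $|\kappa|\le6$.

For each $i\in I$, mark the first vertex of $Q_j$ with $e_i\le6$. List the marked vertices in order as $w_1,w_2,\dots$. There are at most $k$ of them, and $w_1=p_j$. Let $a(i)$ be the index of the vertex marked for $i$. Let $b(v)$ be the largest index with $e'_v(w_{b(v)})\le6$.

Suppose that a shortest path from $p_i$ to $v$ meets $Q_j$. At a common vertex, (6) gives $e_i\le6$ and $e'_v\le6$, so $a(i)\le b(v)$. By (6) again, every $w_c$ with $a(i)\le c\le b(v)$ gives a detour of at most $18$.

Among these indices, choose $c$ divisible by the largest possible power of two, say $2^t$. It is the only multiple of $2^t$ in this range, so
$$c=2^t\lceil a(i)/2^t\rceil=2^t\lfloor b(v)/2^t\rfloor.$$
Let $U(i,j)$ and $U'(v,j)$ consist of the marked vertices whose indices have the first and the second form, respectively, for some $0\le t\le\ell$. These sets have size $O(\ell)$, and both contain $w_c$.

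*Choosing the paths.* For a dyadic interval $J=[j_1,j_2]\subseteq I$, put $K_J=Q_{j_1}\cup Q_{j_2}$. Say that $J$ *traps* $v$ if some path from $v$ to a portal $p_i$, with $i\in J$, avoids $K_J$. In that case $j_1<i<j_2$. In particular, a single point traps no vertex.

We claim that two disjoint intervals $J,J'$ cannot both trap $v$. Let $R$ and $R'$ be the corresponding paths, ending at $p_i$ and $p_{i'}$. By (J), $K_{J'}$ meets $R\cup R'$. So it meets $R$, at a vertex $y\in Q_{j'}$, where $j'$ is an end of $J'$. The part of $Q_{j'}$ from $p_{j'}$ to $y$ avoids $K_J$, because tree paths stay together once they meet and $y\notin K_J$. Together with $R$, this part connects $p_i$ to $p_{j'}$ while avoiding $K_J$. This contradicts (J), and proves the claim.

Let $U(i)$ be the union of the $U(i,j)$ over the ends $j$ of all dyadic intervals $J$ with $i\in J\subseteq I$. Let $U'(v)$ be the union of the $U'(v,j)$ over the ends of $I$ and the ends of the children of the intervals that trap $v$. By the claim, at most one interval of each depth traps $v$. So both sets have size $O(\ell^2)$.

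Given $i$ and $v$, take the largest dyadic $J$ with $i\in J\subseteq I$ that does not trap $v$. Either $J=I$, or the parent of $J$ traps $v$. A shortest path from $p_i$ to $v$ meets $Q_j$ for an end $j$ of $J$, and the first part of the proof supplies a common hub. ∎

**Proposition 3.** *Let $P$ be a shortest path in a planar graph $G$, of length at most $\rho\delta$, where $\rho\ge2$ and $\delta>0$. One can assign $O(\sqrt\rho\log^7\rho)$ hubs to each vertex so that, for all vertices $u,v$ and all $z\in P$, some common hub $w$ of $u$ and $v$ satisfies*
$$\mathrm{dist}(u,w)+\mathrm{dist}(w,v)\le\mathrm{dist}(u,z)+\mathrm{dist}(z,v)+\delta.$$

*Proof.* If $P$ is a single vertex, use it as the only hub. Otherwise, take the smallest $k=2^\ell\ge4$ with $22\ell^2\rho\le k-1$. Then $k=O(\rho\log^2\rho)$. Rescale the lengths so that $P$ has length $k-1$. After rescaling, $\delta\ge22\ell^2$.

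Subdivide edges of $P$ so that it has a vertex $p_i$ at distance $i$ from its start, for each $i\in Z$. At the end, we replace any hub created by subdivision with the two ends of its original edge. A shortest path from $u$ to that hub passes through one of these ends, so the error does not increase.

Cut a plane embedding open along $P$. That is, duplicate the edges and inner vertices of $P$, and attach every other edge to the copy on its own side. In the resulting plane graph $H$, the two copies $P^1,P^2$ bound a face. The projection from $H$ to $G$ does not increase distances.

Choose one copy $\hat u$ of each vertex $u$. For $t\in\{1,2\}$, put $g_u^t(i)=\mathrm{dist}_H(\hat u,p_i^t)$, where $p_i^t$ is the copy of $p_i$ on $P^t$. By Lemma 1, this defines two profile families. Since $P$ is a shortest path, some shortest path from $u$ to $p_i$ follows $P$ from the moment it first reaches it. Such a path lifts to $H$, so
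$$\mathrm{dist}_G(u,p_i)=\min\{g_u^1(i),g_u^2(i)\}.\tag{7}$$

Apply Proposition 2 to the two families. Apply Lemma 8 to each bundle $(I,X)$, and fix a member $g_X\in X$. For each of its two profiles $f$, the vertex $u$ receives the projections of the following sets:

- the set $U'(\hat u)$, for every bundle containing $f$;
- the set $U(i)$, for every bundle $(I,X)$ in the list of $f$, where $i\in I$ minimizes $f+g_X$.

This gives $O(\ell^6\sqrt k)=O(\sqrt\rho\log^7\rho)$ hubs per vertex.

Consider $u,v$ and $z\in P$. Some portal is within $1/2$ of $z$. By (7), there are profiles $f$ of $u$ and $g$ of $v$ with
$$\min_Z(f+g)\le\mathrm{dist}_G(u,z)+\mathrm{dist}_G(z,v)+1.$$
Take the bundle $(I,X)$ given by Proposition 2. By symmetry, assume that $g\in X$ and that the bundle is in the list of $f$. The index $i$ chosen by $u$ satisfies $f(i)+g(i)\le\min_I(f+g)+6$. Lemma 8 gives a common hub $w$ with
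$$\mathrm{dist}_G(u,w)+\mathrm{dist}_G(w,v)\le f(i)+g(i)+18.$$
The total error is at most $14\ell^2+29\le22\ell^2\le\delta$. ∎

### 3.3 The general case

We need the following form of the separator theorem [21]. For every rooted spanning tree of an $n$-vertex planar graph, there are two root paths whose removal leaves components with at most $2n/3$ vertices each.

To avoid any dependence on the edge lengths, we combine a volume-growth argument, as in [12], with the least-element lists of Cohen [8].

*Proof of Theorem 1.* Apply the separator theorem to a shortest-path tree, and recurse on the remaining components. Each vertex belongs to $O(\log n)$ of the resulting subgraphs $G'$. The two separator paths of $G'$ are shortest paths of $G'$.

A *scale* is a number $\Delta=2^j$ with $j\in\mathbb Z$, and we put $\delta=\varepsilon\Delta/4$. Let $B(u,t)$ be the closed ball of radius $t$ around $u$ in $G$. Call $\Delta$ *active* for $u$ if
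$$|B(u,\delta)|\le|B(u,3\Delta)|/2.$$
The function $\log|B(u,t)|$ increases from $0$ to $\log n$. At an active scale, it increases by at least $1$ on $[\delta,3\Delta]$. Each $t$ lies in $O(\log(2/\varepsilon))$ of these ranges. Hence $u$ has $O(\log(2/\varepsilon)\log n)$ active scales.

For a pair $u\ne v$, its scale is the one with $\Delta/2<\mathrm{dist}(u,v)\le\Delta$. An additive error of $2\delta$ is then at most $\varepsilon\,\mathrm{dist}(u,v)$.

*Pairs whose scale is active for both ends.* For a scale $\Delta$, partition the vertices of each separator path of each $G'$ into segments. The $i$-th segment consists of the vertices whose distance from the start of the path lies in $[i\Delta,(i+1)\Delta)$. Apply Proposition 3 to each segment, in $G'$, with $\rho=4/\varepsilon$. A vertex $u$ of $G'$ keeps the resulting hubs only if $\Delta$ is active for $u$ and the segment is within distance $\Delta$ of $u$ in $G'$.

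The vertices of a separator path that are within $\Delta$ of $u$ are within $2\Delta$ of each other along the path. So they lie in at most three segments. Summing over subgraphs and active scales, $u$ keeps $O(\varepsilon^{-1/2}\log^8(2/\varepsilon)\log^2n)$ hubs.

Fix a shortest path between $u$ and $v$, and let $G'$ be the deepest subgraph containing all of it. The path meets a separator path of $G'$ at a vertex $z$. Both $u$ and $v$ keep the hubs of the segment containing $z$. By Proposition 3, they have a common hub with error at most $\delta$ in $G'$, and hence in $G$.

*The other pairs.* Draw $\lceil3\log n\rceil$ independent random permutations of the vertices. For each permutation and each $t\ge0$, make the first vertex of $B(u,t)$ a hub of $u$. In particular, $u$ is its own hub.

Sort the vertices by distance from $u$. The $i$-th one can be selected only if it precedes all earlier ones in the permutation. These events are independent and have probability $1/i$. By a Chernoff bound, with high probability every vertex receives $O(\log^2n)$ hubs in this way.

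Suppose that the scale of the pair $u,v$ is not active for $u$. We have
$$B(u,\delta)\subseteq B(v,2\Delta)\subseteq B(u,3\Delta).$$
So, with probability more than $1/2$, the first vertex of $B(v,2\Delta)$ lies in $B(u,\delta)$. It is then also the first vertex of $B(u,\delta)$, and it is a common hub with error at most $2\delta$. By a union bound, with high probability every such pair is served by some permutation.

Only the scales that are active for some vertex need to be processed. Every random choice in the construction succeeds with constant probability and can be checked in polynomial time. This gives the stated running time. ∎

## 4 Applications

### 4.1 Labels and spanners

**Corollary 1.** *Planar graphs with integer lengths at most $W$ have distance labels of stretch $1+\varepsilon$ with*
$$O\big(\varepsilon^{-1/2}\log^8(2/\varepsilon)\log^2n\,\log(nW)\big)$$
*bits. For $W=n$, the optimal label length is $\min\{\varepsilon^{-1/2},\sqrt n\}$, up to a factor polylogarithmic in $n$, for every $\varepsilon$.*

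*Proof.* Store each hub together with its distance, using $O(\log(nW))$ bits. For $\varepsilon<1/n$ and $W=n$, use instead the exact labels of [13], which have $O(\sqrt n\log n)$ bits. Observation 1 gives the lower bound. ∎

A *Steiner $(1+\varepsilon)$-spanner* for a set of terminals of $G$ is a graph on a subset of $V(G)$ that contains the terminals. Each edge $xy$ has length $\mathrm{dist}_G(x,y)$, and the distances between terminals are preserved up to a factor $1+\varepsilon$.

**Corollary 2.** *Any $t\ge2$ terminals of a planar graph have a Steiner $(1+\varepsilon)$-spanner with $O(t\,\varepsilon^{-1/2}\log^8(2/\varepsilon)\log^2t)$ edges, in which paths of at most two edges achieve the stretch.*

*Proof.* Choose shortest paths between the terminals, breaking ties consistently. Any two of them intersect in a subpath or not at all, so their union has $O(t^4)$ vertices of degree at least three, as observed in [16]. Suppress its non-terminal vertices of degree two. Apply Theorem 1 to the resulting planar graph, and join every terminal to its hubs. ∎

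### 4.2 Graphs on surfaces

We pass to a bounded part of the universal cover, a standard device used for instance by Kutz [17].

**Corollary 3.** *For every fixed $\gamma$, graphs of Euler genus at most $\gamma$ have hub labelings of stretch $1+\varepsilon$ with $O(\varepsilon^{-1/2}\log^8(2/\varepsilon)\log^2n)$ hubs per vertex.*

*Proof.* We may assume a cellular embedding in a surface of Euler genus $\gamma\ge1$. Break ties so that shortest paths are unique, and take a shortest-path tree. By the tree–cotree decomposition [11], there are $\gamma$ non-tree edges which, together with the root paths to their ends, form a graph $K$ whose complement is an open disk.

Split $K$ at its branch vertices, at the root, and at the ends of these edges. This gives $O(\gamma)$ segments, each of which is a single edge or a shortest path. A shortest path meets each segment in at most two subpaths. It is therefore a concatenation of $O(\gamma)$ subpaths, each lying in a segment or having its interior disjoint from $K$.

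The universal cover is a plane or a sphere, tiled by copies of the disk. A closed tile contains $O(\gamma)$ lifts of any vertex and touches $O(\gamma^2)$ other tiles. Every lift of one of the subpaths above lies in a single closed tile. So the tiles within $O(\gamma)$ steps of a fixed tile contain a lift of every shortest path.

The lifted graph in these tiles is planar, and the number of lifts of each vertex is bounded in terms of $\gamma$. Apply Theorem 1 to its components. Give each original vertex the projections of the hubs of all its lifts. Projection does not increase distances, and a lifted shortest path keeps its length, so the stretch is at most $1+\varepsilon$. ∎

## 5 Open problems

Thorup's labels also apply to planar digraphs [25], and those of Abraham and Gavoille to all minor-free graphs [3]. Our proof covers neither case. Identity (7) can fail in a digraph, because a shortest path may cross a separator backwards many times. Lemma 1 can fail in the presence of a vortex. *Is the exponent of $1/\varepsilon$ equal to $1/2$ for these classes as well?*

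We have not tried to optimize the power of $\log(2/\varepsilon)$. It would also be interesting to remove the second factor $\log n$, which comes from the active scales. *Do $O(\varepsilon^{-1/2}\log n)$ distances per vertex suffice in planar graphs?*
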